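# A short proof of the constant integrality gap for capacitated facility location

Claude

*Autonomous unpublished manuscript*

**Abstract.** An, Singh and Svensson proved that their multi-commodity flow relaxation of metric capacitated facility location can be rounded in polynomial time within a factor of 288. Kao simplified the rounding and lowered the factor to 9.0927. We give a simpler, self-contained proof with factor 8. It consists of one minimum cut and one induction, whose step is an averaging argument. Two short additions bound the integrality gap by 6 and give a 4.12-approximation algorithm, improving on the ratio $5+\varepsilon$ of local search.

## 1. Introduction

In *capacitated facility location* (CFL) we are given facilities $\mathcal F$, clients $\mathcal D$, and a metric $c$ on $\mathcal F\cup\mathcal D$. Facility $i$ has an opening cost $o_i\ge0$ and an integer capacity $U_i\ge 0$. We must open some facilities and assign every client to an open facility, with at most $U_i$ clients at $i$. The goal is to minimize the opening costs plus the assignment distances. We assume that the instance is feasible and, after scaling, that all costs are integers.

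The letters $i,k$ denote facilities and $j,l$ denote clients. For a facility-by-client matrix $x$, write
$$x_{i\bullet}=\sum_j x_{ij},\qquad x_{\bullet j}=\sum_i x_{ij},\qquad c\cdot x=\sum_{i,j}c_{ij}x_{ij}.$$
Also write $o\cdot y=\sum_i o_iy_i$ and $o(A)=\sum_{i\in A}o_i$.

### The relaxation

A *partial assignment* is a matrix $g\ge0$ with $g_{\bullet j}\le1$ and $g_{i\bullet}\le U_i$ for all $i,j$. Given $g$, $x\in[0,1]^{\mathcal F\times\mathcal D}$ and $y\in[0,1]^{\mathcal F}$, the network $\mathrm{MFN}(g,x,y)$ of [2] has nodes $i,i'$ for each facility and $j,j'$ for each client. Commodity $j$ must send $d_j=1-g_{\bullet j}$ units from $j$ to $j'$. All commodities share the following arcs.

| arc | $j\to i$ (forward) | $i\to j$ (backward) | $i\to i'$ | $i'\to j'$ |
|---|---|---|---|---|
| capacity | $x_{ij}$ | $g_{ij}$ | $y_i(U_i-g_{i\bullet})$ | $y_id_j$ |

Let $P$ be the set of all $(x,y)$ for which $\mathrm{MFN}(g,x,y)$ is feasible for every partial assignment $g$. The program **MFN-LP** minimizes $o\cdot y+c\cdot x$ over $P$.

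### Previous results

An, Singh and Svensson [2] proved that MFN-LP is a relaxation of CFL and can be rounded in polynomial time within a factor of 288. Their proof needs an exchange argument on multi-commodity flows and the bicriteria rounding theorem of Abrams et al. [1].

The simplest and strongest earlier proof that we know is Kao's [9], with factor $(10+\sqrt{67})/2\approx9.0927$. It avoids the exchange argument. Its iterative rounding solves a new auxiliary LP in every iteration and bounds the rerouting costs by a primal-dual analysis of these LPs.

The best previous approximation ratio for CFL by any method is $5+\varepsilon$, obtained by Bansal, Garg and Gupta [3] with local search.

### What is new

We prove the main theorem of [2] with 8 in place of 288.

**Theorem 1.** *MFN-LP is a linear programming relaxation of CFL. A deterministic polynomial-time algorithm finds a solution of CFL that costs at most 8 times the optimum of MFN-LP.*

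Two ideas shorten the proof.

1. **Choose the next facility to open with probability proportional to $y_i$.** Rerouted demand travels along three edges, and each of the three has the same expected cost. This replaces the filtering of [1] and the auxiliary LPs and primal-dual analysis of [9].
2. **Take $g$ to be a cheapest integral assignment that fills the facilities on one side of a minimum cut.** The residual demands are then 0 or 1, no decomposition of $g$ is needed for separation, and the forward arcs of each flow path pay for its backward arcs.

The rest of the outline comes from earlier work. The maximum flow into the facilities with large $y_i$ is from [2], which also uses the round-or-cut scheme of Carr et al. [4]. Leaving a little of each client unserved and compensating by scaling is from Kao [9]. So is proportional rerouting, which builds on [1]. Sampling in proportion to LP values is familiar from uncapacitated problems [6, 10].

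Sections 2–4 contain the whole proof. They use only textbook facts: max-flow min-cut, path decomposition of flows, integrality of bipartite $b$-matching polytopes, Farkas' lemma, and the ellipsoid method. Section 5, which Theorem 1 does not need, proves the bounds 6 and 4.12.

## 2. The rounding lemma

In the lemma, $a_{ij}$ is the amount of client $j$ that facility $i$ would serve if it were fully open. We round $y$ while losing at most $b$ from each client.

**Lemma 2.** *Let $S\subseteq\mathcal F$, $R\subseteq\mathcal D$, $b>0$, $a\in[0,b]^{S\times R}$ and $y\in[0,1]^S$. Put $x_{ij}=y_ia_{ij}$ and $\Phi=o\cdot y+3\,c\cdot x$. Then there are $A\subseteq S$ and $w\in\mathbb R_{\ge0}^{A\times R}$ with*
$$w_{i\bullet}\le 2a_{i\bullet}\quad(i\in A),\qquad w_{\bullet j}\ge x_{\bullet j}-b\quad(j\in R),\qquad o(A)+c\cdot w\le\Phi .$$
*With $\Phi+\varepsilon$ in place of $\Phi$, they can be found deterministically in time polynomial in the size of the rational input and in $\log(1/\varepsilon)$.*

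*Proof.* We use induction on $|S|$. Discard every client with $x_{\bullet j}\le b$, since it needs no service. Then discard every facility with $x_{k\bullet}=0$. This does not increase $\Phi$ or any $a_{i\bullet}$, and it preserves $x_{\bullet j}$ for the remaining clients. If no client remains, take $A=\emptyset$.

**The step.** Otherwise let $Y=\sum_k y_k>0$, and pick a facility $i$ with probability $y_i/Y$. Spread each amount $a_{il}$ over the facilities that currently serve $l$, by setting
$$m_{kl}=a_{il}\,\frac{x_{kl}}{x_{\bullet l}}.$$
Then define
$$\sigma_k=\frac{m_{k\bullet}}{x_{k\bullet}},\qquad \Delta_{kj}=\sigma_kx_{kj}.$$
Since $a_{il}\le b<x_{\bullet l}$, we have $m\le x$ and hence $0\le\sigma_k\le1$.

Open $i$, and move to it a $\sigma_k$ fraction of the load of every facility $k$, including $k=i$. Thus $\Delta_{kj}$ units of client $j$ move from $k$ to $i$. The total amount moved is $\sum_k m_{k\bullet}=a_{i\bullet}$. What remains is
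$$y'_k=(1-\sigma_k)y_k,\qquad x'_{kj}=y'_ka_{kj}=x_{kj}-\Delta_{kj},\qquad \Phi'=o\cdot y'+3\,c\cdot x'.$$

**Its cost.** The triangle inequality along $j,k,l,i$ gives
$$\sum_{k,j}c_{ij}\Delta_{kj}\ \le\ \sum_{k,j,l}\frac{x_{kj}m_{kl}}{x_{k\bullet}}\,(c_{kj}+c_{kl}+c_{il})\ =\ c\cdot\Delta+c\cdot m+\sum_l c_{il}a_{il}.$$
We have $\mathbb E[a_{il}]=x_{\bullet l}/Y$. Hence $\mathbb E[m]=x/Y$, $\mathbb E[\sigma_k]=1/Y$ and $\mathbb E[\Delta]=x/Y$. So the first two terms on the right each have expectation $c\cdot x/Y$. The third has the same expectation, because $y_ia_{il}=x_{il}$. Since $\mathbb E[o_i]=o\cdot y/Y$,
$$\mathbb E\Big[o_i+\sum_{k,j}c_{ij}\Delta_{kj}\Big]\ \le\ \frac{\Phi}{Y}\ =\ \mathbb E[\Phi-\Phi'].$$
We can therefore fix a facility $i$ with
$$o_i+\sum_{k,j}c_{ij}\Delta_{kj}\le\Phi-\Phi'.\tag{1}$$

**The induction.** Let $i$ also keep its remaining load, so that $w_{ij}=\Delta_{\bullet j}+x'_{ij}$. Then
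$$w_{i\bullet}=a_{i\bullet}+y'_ia_{i\bullet}\le2a_{i\bullet}.$$
Now delete facility $i$ from $(a,y')$. This lowers $\Phi'$ by at least $\sum_jc_{ij}x'_{ij}$, the cost of the load that $i$ kept. By (1), the total decrease of $\Phi$ pays for opening $i$ and for row $i$ of $w$. The remaining column sum of client $j$ is exactly $x_{\bullet j}-w_{ij}$. The induction hypothesis, applied to $(a,y')$ without $i$, supplies the rest of $A$ and $w$.

**Running time.** Find an $i$ satisfying (1) by trying all facilities. To keep the numbers short, round each $y'_k$ up to a multiple of $2^{-s}$ before each recursive call. This keeps $y'\le1$ and can only increase the column sums. Over all calls it adds at most $|S|\,2^{-s}(o(S)+3\,c\cdot a)$ to $\Phi$, which is at most $\varepsilon$ for a polynomially large $s$. ∎

## 3. Rounding MFN-LP

Fix an integer $K\ge3$, and put
$$\beta=\frac K{K-1},\qquad V(x,y)=K\,o\cdot y+7\beta\,c\cdot x.$$
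For Theorem 1 we take $K=8$, so that $V(x,y)=8(o\cdot y+c\cdot x)$. Other values of $K$ are used only in Section 5.

**Proposition 3.** *Given $(x,y)$ with entries in $[0,1]$, we can compute in polynomial time an integral partial assignment $g$ with the following property. If $\mathrm{MFN}(g,x,y)$ is feasible, then CFL has a solution of cost at most $V(x,y)$. In that case a solution of cost at most $V(x,y)+\varepsilon$ can be found in time polynomial in the input size and $\log(1/\varepsilon)$.*

*Proof.* Let $I=\{i:y_i\ge1/K\}$ and $S=\{i:0<y_i<1/K\}$.

**Choosing $g$.** Consider the following single-commodity network. A source has an arc of capacity 1 to each client. Client $j$ has an arc of capacity $\beta x_{ij}$ to each $i\in I$. Each $i\in I$ has an arc of capacity $U_i$ to a sink.

Take a maximum flow, and let $z_{ij}$ be its value on the arc $j\to i$. Let $J\subseteq\mathcal D$ and $T\subseteq I$ be the clients and facilities on the source side of a minimum cut. Arcs leaving the source side are saturated, and arcs entering it carry no flow. Therefore:

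- (a) $z$ fully assigns every client outside $J$, using only facilities in $I\setminus T$;
- (b) $z$ fills every facility in $T$ to capacity, using only clients in $J$;
- (c) $z_{ij}=\beta x_{ij}$ for all $i\in I\setminus T$ and $j\in J$.

Let $g$ be a cheapest partial assignment supported on $T\times J$ that fills every facility in $T$. It exists by (b), and we may take it integral. Also by (b),
$$c\cdot g\le\sum_{i\in T,\,j\in J}c_{ij}z_{ij}.\tag{2}$$
Let $R$ be the set of clients in $J$ that $g$ leaves unassigned.

**Reading the flow.** Suppose that $\mathrm{MFN}(g,x,y)$ has a feasible flow. Keep only the commodities $j\in R$, each of which has demand 1. Decompose them into simple paths, discarding cycles. Each path has the form
$$j=j_0\to i_1\to j_1\to\cdots\to i_r\to j_r\to i\to i'\to j'\qquad(r\ge0),$$
where $g$ assigns $j_p$ to $i_p$ for $1\le p\le r$. In particular, $j_r\in J$. Also $i\notin T$, since otherwise the arc $i\to i'$ would have capacity 0.

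Let $h_{ij}$ be the flow of commodity $j\in R$ on the arc $i\to i'$. Then $h_{\bullet j}=1$, and $h$ vanishes on $T$. The capacities of the last three arcs of the paths give
$$h_{i\bullet}\le\sum_{l\in J}x_{il},\qquad h_{i\bullet}\le y_iU_i,\qquad h_{ij}\le y_i.\tag{3}$$

For a path as above, replacing the pairs $(i_p,j_p)$ of $g$ by the pairs $(i_p,j_{p-1})$ gives another partial assignment on $T\times J$ that fills $T$. Since $g$ is cheapest, the total length of the backward arcs of the path is at most that of its forward arcs. By the triangle inequality, $c_{ij}$ is then at most twice the total length of the forward arcs. Sum over all paths, weighted by their flow. Since the forward arcs have capacities $x$, we get
$$c\cdot h\le2\,c\cdot x.\tag{4}$$

**Rounding.** Apply Lemma 2 to $S$ and $R$ with opening values $Ky_i<1$ and with
$$b=\beta-1=\frac\beta K\le\frac12,\qquad a_{ij}=\frac{b\,h_{ij}}{y_i}.$$
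By (3), $a_{ij}\le b$ and $2a_{i\bullet}\le U_i$. The matrix called $x$ in the lemma is $\beta h$ restricted to $S$. Let $A$ and $w$ be the result.

Open $I\cup A$, and serve the clients as follows:

- the clients outside $J$ according to $z$;
- the clients in $J\setminus R$ according to $g$;
- the clients in $R$ according to $\beta h$ on $I$ and according to $w$ on $A$.

*Every client is served.* For $j\notin J$ this is (a), and for $j\in J\setminus R$ it is the definition of $R$. By (3), $h$ is supported on $I\cup S$. So a client $j\in R$ receives at least $\beta h_{\bullet j}-b=1$.

*Capacities are respected.* A facility $i\in T$ is used only by $g$. A facility $i\in A$ has load $w_{i\bullet}\le2a_{i\bullet}\le U_i$. By (3) and (c), a facility $i\in I\setminus T$ has load
$$\sum_{j\notin J}z_{ij}+\beta h_{i\bullet}\ \le\ \sum_{j\notin J}z_{ij}+\sum_{j\in J}\beta x_{ij}\ =\ z_{i\bullet}\ \le\ U_i.$$

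*The cost is at most $V(x,y)$.* Opening $I$ costs at most $K\sum_{i\in I}o_iy_i$. By (2), serving the clients outside $R$ costs at most $c\cdot z\le\beta\,c\cdot x$. By Lemma 2 and (4), opening $A$ and serving $R$ costs at most
$$K\sum_{i\in S}o_iy_i+3\beta\,c\cdot h\ \le\ K\sum_{i\in S}o_iy_i+6\beta\,c\cdot x.$$
These three bounds sum to $V(x,y)$.

After dropping any excess service, we have a feasible fractional assignment to $I\cup A$. By integrality, a minimum-cost integral assignment to $I\cup A$ costs no more. The algorithmic form of Lemma 2 adds at most $\varepsilon$ to the cost, and all other steps take polynomial time. ∎

## 4. Proof of Theorem 1

Proposition 3 gives the bound on the integrality gap. The remaining points are routine and follow [2].

**MFN-LP is a linear program.** For fixed $(x,y)$, the demands and capacities are affine in $g$. Every partial assignment is a convex combination of integral ones, and we can take the same combination of their flows. So the integral $g$ suffice to define $P$.

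For integral $g$, the flow constraints form a system $Mf\le r_g(x,y)$. Here $M$ is a $\{0,\pm1\}$-matrix of polynomial size, and $r_g$ is affine with integer coefficients of polynomial bit length. By Farkas' lemma, the system is solvable if and only if $\lambda^\top r_g(x,y)\ge0$ for every vertex $\lambda$ of
$$\{\lambda\ge0:\ \lambda^\top M=0,\ \lambda^\top\mathbf 1=1\}.$$
Thus $P$ is defined by finitely many inequalities, each of polynomial bit length. If $\mathrm{MFN}(g,x,y)$ is infeasible for a given integral $g$, linear programming finds a violated one.

**MFN-LP is a relaxation.** Let $(x,y)$ be an integral solution of CFL, and let $g$ be integral. Split each facility $i$ into $U_i$ *slots*, and view $x$ and $g$ as matchings of clients to slots. From each client $j$ not covered by $g$, follow edges of $x$ and $g$ alternately for as long as possible.

These paths are disjoint. Since $x$ covers every client, each path ends at a slot used by $x$ but not by $g$. So its last facility $i$ is open, and at most $U_i-g_{i\bullet}$ paths end at $i$. Sending commodity $j$ along its path and then along $i\to i'\to j'$ gives a feasible flow.

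**The algorithm.** Let $V^*=\min_PV$. Given a separation oracle for a polytope defined by inequalities of polynomial bit length, the ellipsoid method finds a point of the polytope or proves it empty in polynomial time [7]. For a guess $\gamma$, run it on $P\cap\{V\le\gamma\}$.

At a query point $(x,y)$, first check $0\le x,y\le1$ and $V(x,y)\le\gamma$. Then compute $g$ as in Proposition 3.

- If $\mathrm{MFN}(g,x,y)$ is infeasible, return a violated inequality.
- Otherwise stop, and output a solution of cost at most $\gamma+\varepsilon$.

If the method itself returns a point of the polytope, round that point in the same way. Every inequality we return is valid, so we obtain a solution whenever $\gamma\ge V^*$. Binary search on $\gamma$ therefore gives a solution of cost at most $V^*+2\varepsilon$.

This cost is an integer. The value $V^*$ is attained at a vertex of $P$, so its denominator is at most $2^L$ for a known polynomial $L$. With $\varepsilon<2^{-L-1}$, the cost is therefore at most $V^*$. Taking $K=8$ proves Theorem 1. ∎

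## 5. Two further consequences

### 5.1 A better bound on the gap

**Theorem 4.** *The integrality gap of MFN-LP is at most 6.*

*Proof.* We claim that the existence statement of Lemma 2 also holds with $\Phi=o\cdot y+2\,c\cdot x$ and the weaker load bound $w_{i\bullet}\le3a_{i\bullet}$. Given this, run Section 3 with $K=6$ and $\beta=6/5$. The loads on $A$ are at most $3U_i/5$, and the cost is at most
$$6\,o\cdot y+\beta\,c\cdot x+2\beta\,c\cdot h\ \le\ 6(o\cdot y+c\cdot x).$$

To prove the claim, choose $i$, $m$ and $\sigma$ as in Lemma 2. Write $\tau_l=a_{il}/x_{\bullet l}\in[0,1]$, so that $m_{kl}=\tau_lx_{kl}$. This time, move $\Delta=m+p$ to $i$, where
$$p_{kj}=\sigma_k(1-\tau_j)x_{kj}.$$
At most $2a_{i\bullet}$ units move. What remains is given by $y'_k=(1-\sigma_k)y_k$ and $a'_{kj}=(1-\tau_j)a_{kj}\le a_{kj}$.

Moving $m$ costs $\sum_lc_{il}a_{il}$, which has expectation $c\cdot x/Y$. For $p$, write
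$$p_{kj}=\sum_lq_{kjl},\qquad q_{kjl}=(1-\tau_j)\tau_l\,\frac{x_{kj}x_{kl}}{x_{k\bullet}}.$$
Since $\mathbb E[\tau_j]=\mathbb E[\tau_l]=1/Y$, the expectation of $q_{kjl}$ is symmetric in $j$ and $l$. Also $\sum_{k,j}q_{kjl}\le a_{il}$. Hence the expected cost of moving $p$ is at most
$$\mathbb E\sum_{k,j,l}q_{kjl}(c_{kj}+c_{kl}+c_{il})\ \le\ 2\,\mathbb E[c\cdot p]+\frac{c\cdot x}Y.$$
Including $o_i$, the step has expected cost at most
$$\frac{o\cdot y+2\,c\cdot x}{Y}+2\,\mathbb E[c\cdot p]=\mathbb E[\Phi-\Phi'].$$
So (1) holds for some $i$, and the induction finishes as before, with $(a',y')$ in place of $(a,y')$. ∎

### 5.2 An approximation ratio below 5

We combine our rounding with cost scaling and greedy augmentation, as developed for the uncapacitated problem in [5, 8, 12]. This guarantee is relative to the integral optimum.

**Theorem 5.** *CFL has a deterministic polynomial-time 4.12-approximation algorithm.*

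*Proof.* For a set $A$ of facilities with enough total capacity, let $C(A)$ be the minimum cost of assigning all clients to $A$. Let $O$ be the open set of an optimal solution. Put $F^*=o(O)$, $C^*=C(O)$ and $t(A)=C(A)-C^*$.

We need the following standard inequality (cf. [11]):
$$\sum_{i\in O\setminus A}\big(C(A)-C(A\cup\{i\})\big)\ \ge\ t(A).\tag{5}$$
To see it, view optimal assignments to $A$ and to $O$ as matchings $N$ and $N^*$ of clients to slots. Both cover all clients, so each component of their symmetric difference contains at most one slot unused by $N$. Switching $N$ along all components saves $t(A)$ in total. A component with no slot outside $A$ cannot give a positive saving, because $N$ is optimal. The components containing a slot of a given $i\in O\setminus A$ use only $A\cup\{i\}$, so together they save at most $C(A)-C(A\cup\{i\})$. This proves (5).

**Algorithm.** Let $\delta=3.05$. Run the algorithm of Section 4 with $K=3$ and opening costs $\delta o$. It returns a set $A_0$ with
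$$\delta\,o(A_0)+C(A_0)\le3\delta F^*+10.5\,C^*.\tag{6}$$
Add all zero-cost facilities to $A_0$, which preserves (6). Then add the other facilities one at a time, always choosing one that maximizes $(C(A)-C(A\cup\{i\}))/o_i$ for the current set $A$. Output the cheapest solution seen.

**Analysis.** If $F^*=0$, then $O\subseteq A_0$ and so $C(A_0)\le C^*$. Together with (6), this gives $o(A_0)+C(A_0)\le(1+9.5/\delta)C^*\le4.12\,C^*$.

Otherwise define the concave function
$$\varphi(t)=\begin{cases}t,&t\le F^*,\\ F^*\big(1+\ln(t/F^*)\big),&t>F^*.\end{cases}$$
Its tangent at $\delta F^*$ gives $\varphi(t)\le t/\delta+F^*\ln\delta$ for all $t$.

Consider a step taken while $t=t(A)>F^*$. Suppose it adds $i$ and lowers $C$ by $G$. By (5) and the greedy choice, $G/o_i\ge t/F^*$. Hence
$$o_i\le\varphi'(t)\,G\le\varphi(t)-\varphi(t-G).$$
So $o(A)+\varphi(t(A))$ does not increase until we first reach a set $A$ with $t(A)\le F^*$. We do reach one, because $t(\mathcal F)\le0$. For that set,
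$$\begin{aligned}o(A)+C(A)&=o(A)+\varphi(t(A))+C^*\\&\le o(A_0)+\frac{C(A_0)-C^*}{\delta}+F^*\ln\delta+C^*\\&\le(3+\ln\delta)F^*+\Big(1+\frac{9.5}\delta\Big)C^*,\end{aligned}$$
where the last step uses (6). Both coefficients are less than 4.12. ∎
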